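\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\F}{{\mathcal F}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sJ}{{\mathcal J}}
\newcommand{\PN}{{\mathbb P}}
\newcommand{\KC}{{\mathbb C}}
\newcommand{\KQ}{{\mathbb Q}}
\newcommand{\KR}{{\mathbb R}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tw}[1]{\langle #1\rangle}

\numberwithin{equation}{section}
\swapnumbers
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{0.\arabic{maintheorem}}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{abs}[equation]{}

\begin{document}

\title[Almost flat Calabi--Yau manifolds]{Almost semistable restricted tangent bundles
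and Calabi--Yau threefolds with small second Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $X$ be a complex projective manifold of dimension $n\ge 2$ with an ample
divisor $H$. Biswas \cite{Bis} asked for which $X$ the tangent bundle is
semistable on every curve. The condition means that $T_X$ is $H$--semistable
with equality in Bogomolov's inequality. Jahnke and Radloff \cite{JR} showed
that only \'etale quotients of abelian varieties satisfy it. When $K_X\equiv0$,
this is Yau's theorem \cite{Yau} on the equation $c_2(X).H^{n-2}=0$. There are
now versions for singular varieties \cite{SW,LT,GKP} and for foliations
\cite{Dr2}. H\"oring and Peternell \cite{HP} proved that the cotangent bundle
of an irreducible Calabi--Yau or symplectic variety is not even pseudoeffective.

These results do not say how {\em close} to the flat case a manifold can come.
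For $H=K_X$ ample, the Miyaoka--Yau inequality gives a definite distance. For
$K_X\equiv 0$ it gives none, and since no boundedness theorem is available, one
cannot argue by compactness. The inequalities of \cite{KW} (see also
\cite{Ka}) bound $c_2(X).H$ from above. We bound it from below, for threefolds
of arbitrary Picard number and with an absolute constant, apart from two kinds
of degeneration.

Let $K_X\equiv0$. A {\em contraction} of $X$ is a birational map
$X\dashrightarrow\bar X$, whose inverse contracts no divisor, onto a projective
variety with canonical singularities and $K_{\bar X}\equiv0$. The identity is
allowed. We call $X$ {\em decomposable} if some contraction has a
quasi--\'etale cover which is an abelian variety or a product of two varieties
of positive dimension. We call a line bundle $M$ {\em intermediate} if its
numerical dimension in the sense of Nakayama \cite{Na} satisfies
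$0<\kappa_\sigma(M)<n$.

\begin{maintheorem}\label{Main}
There is an absolute constant $\epsilon>0$ with the following property. Let $X$
be a smooth projective threefold with $K_X\equiv0$, let $H$ be ample, and suppose
\[\delta:=\frac{c_2(X).H}{(H^3)^{1/3}}<\epsilon .\]
Then one of the following holds.
\begin{enumerate}
\item Some contraction of $X$ has a quasi--\'etale cover which is an abelian
threefold or the product of a surface and an elliptic curve.
\item There is an intermediate line bundle $M$ on $X$ with
$M.H^2\le(\delta/\epsilon)^{1/864}(H^3)^{2/3}$.
\end{enumerate}
\end{maintheorem}

Both degenerations occur. On the crepant resolution of $E^3/\mu_3$, where $E$ is
the elliptic curve with an automorphism of order three, $\delta$ tends to zero as
the exceptional planes shrink. On a threefold fibered in abelian surfaces $F$, it
tends to zero along $H+tF$, $t\to\infty$. If a multiple of the bundle $M$ in 2.)
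is effective, then $M$ defines a fibration on a minimal model by log abundance.
We do not prove effectivity, and we do not use abundance.

The theorem bounds the degree in terms of the second Chern number. Wilson's
boundedness problem \cite{Wi} fixes the whole cubic form and the class $c_2$.
In the following statement one number is bounded and the Picard number is free.

\begin{maincorollary}\label{Bounded}
Consider indecomposable threefolds with $K_X\equiv0$ and without intermediate
line bundles. For every $b$, those having an ample line bundle $H$ with
$c_2(X).H\le b$ form finitely many deformation families.
\end{maincorollary}

We deduce \eqref{Main} from a uniform version of the theorem of H\"oring and
Peternell, valid in all dimensions. Let $\xi$ be the tautological class on
$\PN(\Omega_X)$. Let $\sigma=\sigma(X,H)>0$ be the minimum of $1$ and of the
numbers $M.H^{n-1}/(H^n)^{(n-1)/n}$ with $M$ intermediate.

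\begin{maintheorem}\label{Psef}
For every $n\ge2$ there is $\epsilon_n>0$ with the following property. Let $X$
be an indecomposable projective $n$--fold with $K_X\equiv0$, let $H$ be ample,
and let $L$ be an $\KR$--divisor on $X$ such that $\xi+L$ is pseudoeffective. Then
\[L.H^{n-1}\ \ge\ \epsilon_n\,\sigma^{16n^3}\,(H^n)^{(n-1)/n}.\]
\end{maintheorem}

By \cite{BDPP}, such an $X$ is covered by curves $\nu:C\to X$ for which
$\nu^*T_X$, a bundle of degree zero, has a line subbundle of degree at least
$\frac12\epsilon_n\sigma^{16n^3}H.C/(H^n)^{1/n}$. So Biswas' condition fails by
a definite amount. We have not tried to optimize the exponents.

Here is the plan. Suppose $\xi+L$ is pseudoeffective and $L$ has very small
degree. Then a small twist of $\Omega_X$ is weakly positive \eqref{WP}. This
gives big divisors $N_1$ on $\PN(\Omega_X)$ and $N_2$ on
$\PN(\Omega_{X\times X})$, of large degree $q$ on the fibers and of bounded
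degree on the base. We estimate their widths, i.e.\ their largest vanishing
orders at a very general point, in two ways. A width that is large compared to
the volume yields a foliation of small degree \eqref{Gap}. After a contraction
this foliation is parallel, which forces both widths to be $o(\sqrt q)$
\eqref{Upper}. A Wronskian along the diagonal shows that one of them is at least
of order $\sqrt q$ \eqref{Lower}. Hence $q$ is bounded. Finally, on a threefold we
construct $L$ with degree $O(\sqrt\delta)$ \eqref{Three}. This is the only step
confined to dimension three.

Several ideas come from elsewhere. The use of a projective bundle over
$X\times X$ and of a determinant vanishing on the diagonal is taken from
OpenAI's proof of canonical nonvanishing \cite{OAI}. Cao and P\u aun \cite{CaP}
replaced its Frobenius argument by a Wronskian. There the bundle is built from
$K_X$; we use $\Omega_X$. Successive minima are due to Ambro and Ito \cite{AI},
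and an infinitesimal version to Fulger and Lozovanu \cite{FL}. That gaps produce
fibrations goes back to \cite{EKL,HK}, and the slope count in \eqref{Gap} is in
the manner of \cite{FW}. Section 6 is inspired by Hartshorne's theorem on
reflexive sheaves on $\PN_3$ \cite{Ha} and by tilt stability \cite{BMT}.

\section{Preliminaries}

\begin{abs}{\bf Notation.}
We write $a\ll b$ if $a\le Cb$ with $C>0$ depending only on the dimension. The
integer $m$ is sufficiently large and divisible, depending on all data.
$\PN(E)$ is the space of rank one quotients, and pull backs of divisors are
often suppressed. A {\em tensor bundle} is a bundle associated to $T_X$ by a
rational representation of $Gl_n$.

We fix a countable algebraically closed field $k_0\subset\KC$ over which all
data are defined. A point is {\em generic} if it lies on no proper subvariety
defined over $k_0$. Any two generic points are conjugate under
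$\operatorname{Aut}(\KC/k_0)$.
\end{abs}

\begin{abs}\label{Pos}{\bf Positivity.}
We use the following facts.

1.) If $K_X\equiv0$, tensor bundles are $H$--semistable of degree zero
\cite{Yau}. By Mehta--Ramanathan applied to $T_X$, they are all semistable on a
general complete intersection curve of high degree.

2.) If $K_X\equiv0$ and a line bundle $M^{-1}$ maps nontrivially to a tensor
bundle, then $M$ is pseudoeffective. Indeed, up to a power of $K_X$ it receives
a nonzero map from a tensor power of $\Omega_X$, and rank one quotients of these
are pseudoeffective \cite{CP}.

3.) For a $\KQ$--divisor $G$, the twisted sheaf $E\tw G$ is {\em weakly
positive} if $(S^mE)^{**}\otimes m(G+\eta H)$ is generically generated by global
sections for all rational $\eta>0$. Let $\pi:Y\to X$ be a smooth morphism of
projective manifolds. Let $P\sim_\KQ\Delta-\pi^*G$ be a line bundle, where
$\Delta\ge0$ has multiplier ideal $\sJ(\Delta)$. Then
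$\pi_*(K_{Y/X}\otimes P\otimes\sJ(\Delta))\tw G$ is weakly positive
\cite{PT,HPS}. One reduces to $G$ integral by a finite cover of $X$.
\end{abs}

The next lemma is an estimate of Le Potier--Simpson type; compare \cite{La}.

\begin{lemma}\label{LPS}
Let $A=aH$ be very ample. Let $U$ be torsion free of rank $r$, and suppose that
its maximal $H$--slope is at most $\mu H^n$ with $\mu\ge0$. Then
\[h^0(X,U)\le rH^n(\mu+(n+1)a)^n/n!\,.\]
\end{lemma}

\begin{proof}
Let $g:X\to\PN_n$ be a finite projection given by $A$ and put
$J=\lceil\mu/a\rceil$. Since $g^*$ preserves semistability, $U'=g_*U$ has maximal
slope at most $J$. Its rank is $r'=rA^n$. Where $U'$ is locally free, filter
$H^0(U')\otimes\sO$ by the order of vanishing. The $j$--th quotient embeds into
$U'\otimes S^j\Omega_{\PN_n}$. It therefore has rank at most
$r'\binom{j+n-1}{n-1}$ and slope at most $J-j(n+1)/n$. The degrees add up to
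zero, so the average of $j$ is at most $Jn/(n+1)$. This is the average degree of
the monomials of degree $\le J$ in $n$ variables. Hence
$h^0(U')\le r'\binom{J+n}n$.
\end{proof}

\begin{abs}\label{Hol}{\bf Holonomy.}
A projective variety with canonical singularities and $K\equiv0$ has a
quasi--\'etale cover which is a product of an abelian variety and of varieties
whose singular Ricci--flat metrics have holonomy $SU$ or $Sp$ \cite{GGK,HP}. We
call the latter factors {\em irreducible}. Holomorphic sections of tensor bundles
on the regular locus are parallel (\cite{GGK}, Theorem A).

On the regular locus of an irreducible factor, the tangent bundle has no
holomorphic connection. Such a connection would extend to the orbifold charts in
codimension two, so the second orbifold Chern class would have degree zero. By
\cite{LT} the variety would then be a quasi--\'etale quotient of an abelian variety.
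\end{abs}

\begin{lemma}\label{Rigid}
There is $c_0=c_0(n)>0$ with the following property. Let $X$ be indecomposable
and $H^n\ge1$. Let $M$ be a pseudoeffective line bundle with
$M.H^{n-1}<c_0\sigma$. Then some contraction of $X$ has an irreducible
quasi--\'etale cover $\tilde X$ on which $M$ becomes trivial. In particular,
tensors on $X$ with values in $M$ induce parallel tensors on $\tilde X_{\rm reg}$.
\end{lemma}

\begin{proof}
If $M$ were big, then $|m_0M|$ would be birational for some $m_0=m_0(n)$
(\cite{Bir}, Corollary 1.4), and $M.H^{n-1}\ge\vol(M)^{1/n}\ge1/m_0$. So for
$c_0=1/m_0$ the bundle $M$ is neither big nor intermediate. Hence
$\kappa_\sigma(M)=0$, and $M$ is numerically equivalent to an effective
$\KQ$--divisor $D$ \cite{Na}. As $X$ is indecomposable, $H^1(X,\sO_X)=0$, so
$M\sim_\KQ D$. For small $\eta>0$ the klt pair $(X,\eta D)$ has numerical
dimension zero. By \cite{Dr1} it has a minimal model $\bar X$, on which $D$ is
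contracted. There $M$ is torsion. Take its index one cover and apply \eqref{Hol}.
Outside codimension two, $\bar X$ is an open subset of $X$, which gives the last
assertion.
\end{proof}

\section{Successive minima}

In this section $Y$ is any projective manifold of dimension $d$ and $N$ is a big
$\KQ$--divisor. Put $R_m=H^0(Y,mN)$ and let $y$ be a generic point. For $t\ge0$
let $B_t(y)$ be the common zero set of all $s\in R_m$, for all $m$, with
$\ord_ys>tm$. Put
\[\epsilon_i=\epsilon_i(N)=\min\{t\mid\dim_yB_t(y)\ge i\},\qquad i=1,\dots,d.\]
The minimum exists because $B_t=\bigcap_{t'>t}B_{t'}$. These are the minima of
\cite{AI}, in increasing order. The last one is the {\em width}
$\tau(N)=\sup\ord_y(s)/m$.

We use B\'ezout's inequality in the following form. If $w$ is not a base point
of $|mN|$ and is an isolated intersection point of $d$ members, then their
intersection multiplicity at $w$ is at most $m^d\vol(N)$. To see this, resolve the
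base ideal and move the members in the free part.

Let $V_m\subset S^\bullet\Omega_{Y,y}$ be the span of the leading forms at $y$ of
the elements of $R_m$, so that $\dim V_m=\dim R_m$. For $v\in T_{Y,y}$ put
\[|v|=\sup\{j/m\mid P(v)\ne0\text{ for some }P\in V_m\text{ of degree }j\}.\]
This does not change when $v$ is multiplied by a nonzero scalar. The inequalities
between $\vol(N)$ and $\prod\epsilon_i$ contained in the next lemma are due to
\cite{AI}.

\begin{lemma}\label{Mink}
\begin{enumerate}
\item $\partial_v^jV_m=0$ for $j>m|v|$, and $|v+w|\le|v|+|w|$.
\item Vectors in the tangent cone of $B_t(y)$ have $|v|\le t$. There is a basis
with $|v_i|\le\epsilon_i$.
\item $\prod\epsilon_i\le\vol(N)\le d!\prod|w_i|$ for every basis $w_1,\dots,w_d$.
\end{enumerate}
\end{lemma}

\begin{proof}
1.) As $y$ is generic, a section $s$ of order $j$ at $y$ extends to a holomorphic
family $s_z\in R_m$ with $\ord_zs_z\ge j$. Differentiating in $z$ shows that
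$V_m$ is closed under derivatives. If $\partial_v^jP\ne0$ for a form $P\in V_m$,
then a suitable derivative of $P$ has degree $j$ and does not vanish at $v$. This
gives the first claim. The second follows by expanding $(\partial_v+\partial_w)^j$.

2.) A leading form of degree $>tm$ vanishes on the tangent cone of $B_t(y)$. For
$t=\epsilon_i$ this cone spans a space of dimension at least $i$.

3.) By 1.), $\dim V_m\le\prod(m|w_i|+1)$. This is the upper bound, and with 2.)
it shows $\epsilon_1>0$. Let $0<t_i<\epsilon_i$, so that
$\dim_yB_{t_i}(y)<i$. Choose successively $s_d,\dots,s_1\in R_m$ with
$\ord_ys_i>t_im$ such that $s_d,\dots,s_i$ cut out a set of dimension $i-1$ at
$y$. B\'ezout's inequality gives $\prod t_i\le\vol(N)$.
\end{proof}

\begin{proposition}\label{Gap}
There is $\Lambda=\Lambda(d)\ge4$ with the following property. If
$\epsilon_{k+1}\ge\Lambda\epsilon_k$, then there are a saturated subsheaf
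$\F\subset T_Y$ of rank $k$ and a $k$--dimensional subvariety $F\ni y$ such that:
\begin{enumerate}
\item $F$ is a component of $B_t(y)$ for $\epsilon_k\le t<\epsilon_{k+1}$, and
every $s\in R_m$ vanishes along $F$ to order at least $\ord_ys-\epsilon_km$.
\item $T_{F,w}=\F_w$ for very general $w\in F$.
\item Let $\gamma:C\to Y$ be a smooth projective curve through a generic point.
Suppose $\F$ is a subbundle along $\gamma$ and $\gamma^*T_Y$ is nef. Then
$\deg\gamma^*(T_Y/\F)\ll N.\gamma/\epsilon_{k+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the basis from \eqref{Mink} and let $\F_y$ be the span of $v_1,\dots,v_k$.
On $\F_y$ we have $|v|\le k\epsilon_k$. A vector $v\notin\F_y$ can replace some
$v_l$ with $l>k$ in the basis, so \eqref{Mink}, 3.) gives
\begin{equation}\label{Long}
|v|\ge\epsilon_{k+1}/d!\qquad\text{for }v\notin\F_y.
\end{equation}
For $\Lambda$ large, $\F_y=\{|v|\le d\epsilon_k\}$. This description is
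intrinsic, so $\F_y$ is defined over $k_0(y)$ and determines $\F$.

1.) Let $F$ be a $k$--dimensional component of $B_{\epsilon_k}(y)$ through $y$.
The first claim is clear. For the second we differentiate as in \cite{EKL}.
Spread $F$ out to a family $F_z\ni z$ for $z$ near $y$, with total space
$\mathcal W=\{(z,w)\mid w\in F_z\}$. Extend a section $s$ of order $j$ to a
family $s_z$ as above. For $|\alpha|<j-\epsilon_km$, the section
$\partial_z^\alpha s_z$ has order $>\epsilon_km$ at $z$, so it vanishes on $F_z$.
Since $\mathcal W$ contains the diagonal, it dominates the second factor. The
$z$--directions therefore span its normal space at a general point. Thus $s_z(w)$
vanishes along $\mathcal W$ to order $\ge j-\epsilon_km$. Now put $z=y$.

2.) By 1.), $B_{\epsilon_k}(w)\subset B_{2\epsilon_k}(y)$ for $w\in F$. A very
general $w\in F$ is generic in $Y$, and near it the right hand side is the
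manifold $F$. The left hand side has dimension $k$ at $w$, so it equals $F$
there. Apply \eqref{Mink}, 2.).

3.) Put $\sN=\gamma^*(T_Y/\F)^*\subset\gamma^*\Omega_Y$. Let $\sN/\sN'$ be its
last Harder--Narasimhan quotient, of slope $-D\le0$. Then $\deg\sN\ge-dD$, and we
have to bound $D$. Subsheaves of $\gamma^*\Omega_Y$ have degree $\le0$. Hence the
bundles
\[\sN',\qquad\sN/\sN',\qquad\gamma^*\Omega_Y/\sN\]
have maximal slope at most $0$, $-D$ and $dD$ respectively.

Let $y$ be the image of a very general point of $C$. In a basis of
$\Omega_{Y,y}$ adapted to this filtration, a monomial has a multidegree
$(e_1,e_2,e_3)$. For $s\ne0$ let $e(s)$ be the lexicographically smallest
multidegree occurring in the leading form of $s$. Then $e(ss')=e(s)+e(s')$.
Filter $R_m\otimes\sO_C$ first by the order of vanishing and then by $e$. The
quotient belonging to $e$ embeds into
\[S^{e_1}\sN'\otimes S^{e_2}(\sN/\sN')\otimes
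S^{e_3}(\gamma^*\Omega_Y/\sN)\otimes\gamma^*(mN).\]
Denote by $\bar e_i$ the averages, weighted by the ranks of the quotients. As the
degrees add up to zero,
\[D(\bar e_2-d\bar e_3)\le m\,N.\gamma .\]
By \eqref{Mink}, 1.) we always have $e_3\le d\epsilon_km$.

Choose $v\notin\F_y$ annihilated by $\sN'$. By \eqref{Long}, some
$s_0\in R_{m_0}$ has a leading form of degree $\ge m_0\epsilon_{k+1}/(2\,d!)$
which does not vanish at $v$. Then $e_1(s_0)=0$, so
$e_2(s_0)\ge m_0\epsilon_{k+1}/(4\,d!)$ if $\Lambda$ is large. For $m=2lm_0$ large,
the subspace $s_0^lR_{lm_0}\subset R_m$ has dimension at least
$2^{-d-1}\dim R_m$. Its nonzero elements have $e_2\ge m\epsilon_{k+1}/(8\,d!)$.
Hence $\bar e_2\gg m\epsilon_{k+1}$, with a constant independent of $\Lambda$. For
$\Lambda$ large we get $D\ll N.\gamma/\epsilon_{k+1}$.
\end{proof}

We call $k$ a {\em gap} if $\epsilon_{k+1}\ge\Lambda\epsilon_k$. If there is no
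gap, then $\tau(N)\ll\vol(N)^{1/d}$. Otherwise the largest gap $k$ satisfies
$\tau(N)\ll\epsilon_{k+1}$.

\section{Condition $(*)$ and weak positivity}

In Sections 3 to 5 we work under the following assumption. Here
$c_1=c_1(n)\le1$ is a small positive constant.
\begin{quote}
{\em Condition $(*)$.} $K_X\equiv0$ and $X$ is indecomposable. $H$ is an ample
$\KQ$--divisor with $1\le H^n\le2$. $L$ is a $\KQ$--divisor such that $\xi+L$ is
big, and $\ell:=L.H^{n-1}\le c_1\sigma$.
\end{quote}
Applying \eqref{Pos}, 2.) to multiples of $L-\eta H$ for small $\eta$ shows that
$L$ is big. In particular $\ell>0$.

\begin{proposition}\label{Sesh}
$\epsilon_1(H)\gg\sigma^{n-1}$.
\end{proposition}

\begin{proof}
By \eqref{Mink}, $1\le n!\,\epsilon_1(H)\tau(H)^{n-1}$. So it suffices to show
$\tau(H)\ll1/\sigma$. This is clear if there is no gap. Otherwise let
$\F\subset T_X$ belong to the largest gap and put $M=\det\F^*$. This bundle is
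pseudoeffective. Applying \eqref{Gap} to a complete intersection curve gives
$M.H^{n-1}\ll1/\tau(H)$. If $M.H^{n-1}<c_0\sigma$, then by \eqref{Rigid} the sheaf
$\F$ gives a proper nonzero subspace invariant under $SU(n)$ or $Sp(n/2)$. This is
impossible.
\end{proof}

\begin{proposition}\label{WP}
$\Omega_X\tw{(n+1)L}$ is weakly positive.
\end{proposition}

\begin{proof}
Let $\pi:Y=\PN(\Omega_X)\to X$, so that $K_{Y/X}\sim_\KQ-n\xi$. Choose an effective
$\Delta\sim_\KQ(n+1)(\xi+L)$. If $\sJ(\Delta)$ is trivial on the general fiber,
then the claim is \eqref{Pos}, 3.) with $P=\xi-K_{Y/X}$.

Suppose it is not. On a general fiber, $\sO(n+1)\otimes\sJ(\Delta)$ is globally
generated by Nadel vanishing and Castelnuovo--Mumford regularity. So the
saturation $U$ of $\pi_*(\sO((n+1)\xi)\otimes\sJ(\Delta))$ in $S^{n+1}\Omega_X$ is
a proper nonzero subsheaf.

Let $C$ be a general complete intersection curve. On $\pi^{-1}(C)$ the class
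$n\xi+\eta H$ is ample for all $\eta>0$. Adding a general $\KQ$--divisor in this
class to $\Delta$ does not change the multiplier ideal. Apply \eqref{Pos}, 3.)
over $C$ and let $\eta\to0$. This shows that $U|_C\tw{(n+1)L}$ is nef. Hence the
pseudoeffective line bundle $M=\det U^*$ has $M.H^{n-1}\ll\ell$. For $c_1$ small,
\eqref{Rigid} makes $U$ parallel. But symmetric powers of the standard
representations of $SU(n)$ and $Sp(n/2)$ are irreducible.
\end{proof}

\begin{abs}\label{Setup}{\bf Two big divisors.}
Fix an integer $q$ with $1\le q\le1/\ell$ and put
\[G=(n+1)L+\ell H,\qquad B=H+2qG.\]
Then $B.H^{n-1}\ll1$. The bundle $S^{m_0}\Omega_X\otimes m_0G$ is generically
generated for some $m_0$, and $G$ is big. Dividing $j$ by $m_0$ with remainder,
we see that $S^j\Omega_X\otimes2qmG$ is generically generated for all
$0\le j\le qm$.

For $e=1,2$ let $X_e=X^e$. Let $H_e$ and $B_e$ be the sums of the pull backs of
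$H$ and of $B$ from the factors. Put
\[Y_e=\PN(\Omega_{X_e}),\qquad N_e=q\xi+B_e,\]
where $\xi$ is the tautological class of $Y_e$. By the above,
$S^{qm}\Omega_{X_e}\otimes m(B_e-H_e)$ is generically generated. Together with
\eqref{LPS} this gives
\begin{equation}\label{Vol}
q^{en-1}\ll\vol(N_e)\ll q^{en-1}.
\end{equation}
\end{abs}

\section{Upper bound for the width}

This section proves:

\begin{theorem}\label{Upper}
Under $(*)$ we have $\tau(N_e)\ll\sigma^{-2n^2}q^{(2n-1)/(4n-1)}$ for $e=1,2$.
\end{theorem}

Write $\pi:Y=Y_e\to X_e$, $N=N_e$, $p=en$ and $d=\dim Y=2p-1$. For a saturated
subsheaf $\F\subset T_Y$ of rank $k$, let $k_v$ be the rank of
$\F\cap T_{Y/X_e}$ and put $k_h=k-k_v$. Write $\det\F^*=b\xi+\pi^*M$.

\begin{proposition}\label{Parallel}
$M$ is pseudoeffective. If $k<d$ and $M.H_e^{p-1}<c_0\sigma$, then $k_h\le k_v$.
\end{proposition}

We first deduce the theorem.

\begin{proof}[Proof of \eqref{Upper}]
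If $N$ has no gap, use \eqref{Vol}. Otherwise let $k$ be the largest gap, with
$\F$ and $F$ as in \eqref{Gap}. We have to bound $t=\epsilon_{k+1}$.

Let $C\subset X_e$ be a very general complete intersection curve. On
$\pi^{-1}(C)$ both $\xi$ and $T_Y$ are nef, and $\xi^p=0$. Apply \eqref{Gap}, 3.)
to very general complete intersection curves in $\pi^{-1}(C)$ for the ample class
$\xi+\eta H_e$, and let $\eta\to0$. We get $M.H_e^{p-1}\ll1/t$. So either
$t\ll1/\sigma$ and we are done, or $k_h\le k_v$ by \eqref{Parallel}. Assume the
latter. We construct $d$ members of $|mN|$ in three groups.

First take $d-k$ general sections of order $>tm/2$ at $y$. By \eqref{Gap}, 1.),
$F$ is a component of their intersection, of multiplicity at least
$(tm/4)^{d-k}$. Let $w\in F$ be very general and $x=\pi(w)$. By \eqref{Gap}, 2.),
near $w$ the map $\pi|_F$ is a submersion onto a smooth germ $F'$ of dimension
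$k_h$.

Next put $\varepsilon=\min(1,\epsilon_1(H)/2)$. The sections of $mH_e$ of order
$>\varepsilon m$ at $x$ have $x$ as an isolated common zero. Take $k_h$ of them
cutting out $x$ on $F'$. Multiply them by a section of $m(N-H_e)$ not vanishing at
$w$.

Finally, by \eqref{Setup}, every form of degree $qm$ on $\pi^{-1}(x)$ extends to a
section of $mN$. Extend the $qm$--th powers of $k_v$ linear forms which cut
$F\cap\pi^{-1}(x)$ transversally at $w$.

B\'ezout's inequality at $w$ and \eqref{Vol} give
\[t^{d-k}\varepsilon^{k_h}q^{k_v}\ll q^{p-1}.\]
Put $j=p-1-k_v\le2n-1$. As $k_h\le k_v$, we have $d-k\ge2j+1$. Hence
$t\ll\varepsilon^{-2n}q^{j/(2j+1)}$, and \eqref{Sesh} finishes the proof.
\end{proof}

\begin{proof}[Proof of \eqref{Parallel}]
The inclusion of $\det\F$ is a section $\phi$ of
$\bigwedge^kT_Y\otimes(b\xi+M)$. The relative tangent sequence filters
$\bigwedge^kT_Y$ with quotients
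$\mathcal G_i=\bigwedge^{k-i}T_{Y/X_e}\otimes\pi^*\bigwedge^iT_{X_e}$. The
leading part of $\phi$ is a nonzero section $\phi_0$ of
$\mathcal T_{k_h}\otimes M$, where
$\mathcal T_i=\pi_*(\mathcal G_i\otimes b\xi)$ is a tensor bundle. So $M$ is
pseudoeffective.

Since $H^1(X,\sO_X)=0$, the bundle $M$ is a sum of pull backs of line bundles
$M_i$ from the factors. These are pseudoeffective of degree $<c_0\sigma$. Choose
$\tilde X_i$ for $M_i$ as in \eqref{Rigid}, and transfer everything to
$U=\prod\tilde X_{i,\rm reg}$. There $M$ is trivial and $\phi_0$ is parallel.

Write $T=\bigoplus T_i$ for a tangent space of $U$ and $\Gamma=\prod\Gamma_i$ for
the complexified holonomy group, so $\Gamma_i=Sl(T_i)$ or $Sp(T_i)$. The vectors
$v$ with all $v_i\ne0$ form a single orbit, so $\phi_0$ does not vanish at such a
point $[v]$. Its value is the product of the Pl\"ucker vectors of two subspaces.
They correspond to
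\[\KC v\subset V\subset T,\quad\dim V=k_v+1,\qquad\text{and}\qquad
D\subset T,\quad\dim D=k_h.\]
Let $\mathfrak p_i$ be the space of symmetric bilinear maps
$A:T_i\times T_i\to T_i$ such that each $A(w,\cdot)$ lies in the Lie algebra of
$\Gamma_i$. For $Sl$ it is the trace free part of $S^2T_i^*\otimes T_i$. For $Sp$
it is $S^3T_i^*$. These $\Gamma$--modules are irreducible and pairwise
non--isomorphic.

{\em Claim.} $A(w_i,v_i)\in V$ for all $A\in\mathfrak p_i$ and $w\in D$.

An element $A\in\mathfrak p_i$ defines a homomorphism from the horizontal to the
vertical tangent bundle along the fiber, by $w\mapsto A(w_i,v_i)\bmod v$. Letting
it act on $\phi_0$ as a derivation gives a $\Gamma$--equivariant map
$\psi_i:\mathfrak p_i\to\mathcal T_{k_h-1}$. The claim says that $\psi_i=0$.

The curvature of the $i$--th factor is a $(0,1)$--form with values in the bundle
$\mathfrak p_i$. Its class $\alpha_i\in H^1(U,\mathfrak p_i)$ is the Atiyah class
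of that factor, so $\alpha_i\ne0$ by \eqref{Hol}. The extension class of the
relative tangent sequence is induced by $\sum\alpha_i$. Since $\phi_0$ lifts to
the holomorphic section $\phi$,
\[\sum\psi_i(\alpha_i)=0\quad\text{in }H^1(U,\mathcal T_{k_h-1}).\]
By Schur's lemma, a nonzero $\psi_i$ has an equivariant left inverse which
annihilates the image of $\psi_j$ for $j\ne i$. This would give $\alpha_i=0$. The
claim follows.

For nonzero $w_i,v_i$ the map $\mathfrak p_i\to T_i$, $A\mapsto A(w_i,v_i)$, is
onto. In the symplectic case its transpose is multiplication by $w_iv_i$, which is
injective. In the other case, let $\lambda\in T_i^*$ annihilate the image. Then
the map $T_i\to S^2T_i$, $u\mapsto\lambda(u)w_iv_i$, is multiplication by some
vector. It is therefore zero or injective. As $\dim T_i\ge2$, we get $\lambda=0$.

Let $I$ be the set of $i$ for which $D$ projects nontrivially to $T_i$. We have
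shown $D\subset\bigoplus_{i\in I}T_i\subset V$. If $I$ omits an index, then the
second inclusion is strict because $v\in V$, so $k_h\le k_v$. Otherwise
$k_v=p-1$, and $k<d$ gives $k_h\le p-1$.
\end{proof}

\section{Lower bound for the width}

\begin{theorem}\label{Lower}
Under $(*)$ we have $\sqrt q\ll\tau(N_1)+\tau(N_2)$.
\end{theorem}

\begin{proof}
Write $Y=Y_1$, $Z=Y_2$ and $\tau_e=\tau(N_e)$. We may assume $\tau_2\le q$. By
\eqref{Vol}, $r:=h^0(Z,mN_2)\gg q^{2n-1}m^{4n-1}$.

{\em 1. Sections vanishing along the diagonal.} Embed $Y$ into $Z$ over the
diagonal of $X\times X$ by $[v]\mapsto[v,v]$. The conormal bundle has a filtration
with quotients $\Omega_X$ and $\Omega_X\otimes(-\xi)$. For fixed $t>0$, vanishing
to order at least $tm$ along $Y$ therefore imposes at most
\[\sum_{i+j<tm}h^0(X,S^i\Omega_X\otimes S^j\Omega_X\otimes S^{qm-j}\Omega_X
\otimes2mB)\ll(tm)^{2n}(qm)^{n-1}m^n\]
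conditions on sections of $mN_2$, by \eqref{LPS}. Take $t=c\sqrt q$ with
$c=c(n)>0$ small. Then there are at most $r/2$ conditions.

{\em 2. The Wronskian.} Let $s_1,\dots,s_r$ be a basis of $H^0(Z,mN_2)$ and
consider $\det(s_i(z_j))$ on $Z^r$. Up to a scalar it does not depend on the
basis. Its order at $(z,\dots,z)$ is the sum of the orders of a basis whose
leading forms at $z$ are independent. So its order $w$ along the small diagonal
satisfies $w\le rm\tau_2$, while for $z\in Y$ the order is at least $rtm/2$. Its
Taylor term of order $w$ along the small diagonal is a nonzero section
\[W\in H^0(Z,S^w(\Omega_Z^{\oplus r})\otimes rmN_2),\]
which vanishes along $Y$ to order at least $rm(t/2-\tau_2)$.

{\em 3. Descent.} The group $\KC^*$ acts on $Z$ by scaling the second vector. The
open set $Z^0$ where both vectors are nonzero is a principal $\KC^*$--bundle over
$Y\times Y$. Its cotangent bundle is the pull back of an extension $\mathcal A$ of
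$\sO$ by $\Omega_{Y\times Y}$. The weight spaces of $H^0(Z,mN_2)$ are
\[H^0(Y,i\xi+mB)\otimes H^0(Y,j\xi+mB),\qquad i+j=qm,\quad i,j\ge0.\]
Using a basis of weight vectors, we see that $W$ is a weight vector. So it
descends to $Y\times Y$. Restrict it to $\{y\}\times Y$ with $y$ generic. We
obtain a nonzero section $W_y$ of
\[\mathcal E=S^w(\mathcal A^{\oplus r})|_{\{y\}\times Y}\otimes(b\xi+rmB),
\qquad0\le b\le rqm,\]
which vanishes at $y$ to order at least $rm(t/2-\tau_2)$.

{\em 4. Restriction to a curve.} Let $E$ be the exceptional divisor of the blow up
of $Y$ at $y$. The divisor $N_1-2\tau_1E$ is not pseudoeffective. By \cite{BDPP}
there is a covering family of curves with $N_1.\gamma<2\tau_1E.\gamma$. Let
$\gamma$ be the normalization of a very general member, regarded as a curve in $Y$.

By \eqref{Setup}, $\Omega_X\tw G$ is nef on $\gamma$. So each summand of
$N_1=q(\xi+G)+qG+H$ has nonnegative degree on $\gamma$. Hence $E.\gamma>0$ and
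\[qG.\gamma\le N_1.\gamma,\qquad q\,\xi.\gamma\le N_1.\gamma,\qquad
B.\gamma\le2N_1.\gamma .\]
As $\gamma^*\Omega_X$ has degree zero, its maximal slope is at most
$(n-1)G.\gamma$. Since $\Omega_{Y/X}\subset\Omega_X\otimes(-\xi)$, the maximal
slopes of $\gamma^*\Omega_Y$ and $\gamma^*\mathcal A$ are at most $nG.\gamma$.
Using $w\le rmq$ we find $\mu_{\max}(\gamma^*\mathcal E)\le(n+3)rm\,N_1.\gamma$.

The section $W_y$ does not vanish identically on $\gamma$, and the number of its
zeros is at most this maximal slope. Thus
\[rm(t/2-\tau_2)E.\gamma\le2(n+3)rm\,\tau_1E.\gamma ,\]
that is, $t/2\le\tau_2+2(n+3)\tau_1$.
\end{proof}

\section{Threefolds}

We now drop condition $(*)$. Let $X$ be any smooth projective threefold with
$K_X\equiv0$, and let $A$ be very ample. Put $a=(A^3)^{1/3}$ and $H=A/a$, so that
$H^3=1$. Assume $\delta=c_2(X).H>0$, and let $\pi:Y=\PN(\Omega_X)\to X$.

\begin{theorem}\label{Three}
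There is an $\KR$--divisor $L$ on $X$ with $L.H^2\ll\sqrt\delta$ such that $\xi+L$
is pseudoeffective.
\end{theorem}

Riemann--Roch does not produce sections directly, because $H^2$ may be large. We
remove $H^2$ by modifying the sheaf. Each modification is paid for by a drop in
the discriminant.

\begin{abs}\label{Cost}{\bf The cost of a sheaf.}
Let $W$ be torsion free of rank $r$ and slope $\mu=c_1(W).H^2/r$. Put
\[\Delta(W)=r\mu^2/2-\operatorname{ch}_2(W).H.\]
This is unchanged by twists with multiples of $H$, and does not increase when $W$
is replaced by $W^{**}$. For $W$ semistable it is nonnegative, by Bogomolov's
inequality and the Hodge index theorem.

For $s\in\KR$, let $h(W\tw s)$ be the infimum of $D.H^2$ over all
$\KR$--divisors $D$ on $X$ such that
\[c_1(Q)+\pi^*(s\rk(Q)H+D)\]
is pseudoeffective for every quotient $Q$ of $\pi^*W$, including $Q=0$. The
following rules are immediate.
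\begin{enumerate}
\item If $W'\to W$ is generically onto, then $h(W\tw s)\le h(W'\tw s)$.
\item $h$ is subadditive in short exact sequences, and $h(\sO_X\tw0)=0$.
\item $h(W\tw s)\le h(W\tw{s+t})+rt$ for $t\ge0$.
\end{enumerate}
Put $\bar h(W)=h(W\tw{-\mu})$. A torsion free quotient $Q$ of $\pi^*W$ with kernel
$S$ has $c_1(Q)=\pi^*c_1(W)+c_1(S^*)$. Outside codimension two, $S^*$ is a quotient
of $\pi^*W^*$. Since $c_1(W)-r\mu H$ has degree zero, we get
$\bar h(W)\le\bar h(W^*)$. With rule 1.) this gives
$\bar h(W)=\bar h(W^*)=\bar h(W^{**})$.
\end{abs}

\begin{proposition}\label{Reduce}
Fix $r_0\ge1$ and $u_0\ge a\log(3r_0)$, and put
\[f(W)=\min_{u\ge u_0}\big(ru+\Delta(W)/u\big).\]
There is an absolute constant $C$ such that $\bar h(W)\le Cf(W)$ for every
semistable $W$ with $f(W)\le r_0u_0$.
\end{proposition}

\begin{proof}
We use induction on $\lfloor a^2f(W)\rfloor$. We may assume that $W$ is reflexive;
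then $f(W^*)=f(W)$. Let $u$ attain the minimum. Note that $r\le r_0$ and
$u\ge a\ge1$.

{\em 1. Case: a non--split extension exists.} Suppose that, possibly after
replacing $W$ by $W^*$, there is a non--split sequence
\[0\to P\to E\to W\to0\]
with a line bundle $P\equiv(\mu-s)H$ and $s\ge4u$. Let $E_1,\dots,E_l$ be the
Harder--Narasimhan quotients of $E$, of ranks $r_i$ and slopes $\mu-s_i$. Then
$0\le s_1<\dots<s_l\le s$ and $\sum r_is_i=s$. Additivity of
$\operatorname{ch}_2$ gives
\[\sum\Delta(E_i)=\Delta(W)-\frac{s^2}2+\frac12\sum r_is_i^2
\le\Delta(W)-\frac{s(s-s_l)}2 .\]

If $s_l\le s/2$, then by \eqref{Cost}
\[\bar h(W)\le\sum\bar h(E_i)+s,\qquad
\sum f(E_i)\le f(W)+u-\frac{s^2}{4u}\le f(W)-\frac s2 .\]

If $s_l>s/2$, then $E_l$ has rank one. The map $P\to E_l$ is nonzero because $W$
is semistable. It is not an isomorphism in codimension one, since it would then be
an isomorphism and split the sequence. So $\eta=s-s_l$ is the degree of a nonzero
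effective divisor, and $\eta\ge a^{-2}$. The kernel of $E\to E_l$ maps generically
isomorphically to $W$. Hence
\[\bar h(W)\le\sum_{i<l}\bar h(E_i)+\eta,\qquad
\sum_{i<l}f(E_i)\le f(W)-\frac{s\eta}{2u}\le f(W)-2\eta .\]
In both situations the induction hypothesis applies to the $E_i$ that occur, and
gives the claim as soon as $C\ge2$.

{\em 2. Case: no such extension exists for $W$ or for $W^*$.} For $s\in\KR$ let
$i$ and $j$ be the largest integers with
\[s':=ia+\mu\le s,\qquad s'':=ja-\mu\le s.\]
Let $r(s)$ be the rank of the subsheaf of $W(iA)$ generated by global sections. It
is nondecreasing, vanishes for $s<0$ and equals $r$ for large $s$. There is a
generic isomorphism $\bigoplus_k\sO_X(-i_kA)\to W$ such that, for every $s$,
exactly $r(s)$ of the numbers $i_ka+\mu$ are at most $s$. By \eqref{Cost},
\begin{equation}\label{Integral}
\bar h(W)\le\sum_k(i_ka+\mu)=\int_0^\infty(r-r(s))\,ds .
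\end{equation}

Let $s\ge5u$, so that $s',s''\ge4u$. By Serre duality and our assumption, the
sheaves $W(iA)$ and $W^*(K_X+jA)$ have no $H^2$. As $W$ is reflexive,
$\mathcal Ext^1(W,\sO_X)$ has finite length and the higher $\mathcal Ext$ sheaves
vanish. Hence $\chi(W^*(K_X+jA))\ge-\chi(W(-jA))$. Riemann--Roch gives
\begin{align*}
h^0(W(iA))+h^0(W^*(K_X+jA))&\ge\chi(W(iA))-\chi(W(-jA))\\
&=\frac r6(s'^3+s''^3)+\Big(\frac{r\delta}{12}-\Delta(W)\Big)(s'+s'').
\end{align*}
By \eqref{LPS}, the left hand side is at most
$\big(r(s)(s'+4a)^3+r(s''+4a)^3\big)/6$. So, with an absolute constant $C_1$,
\[r-r(s)\le C_1\Delta(W)/s^2+C_1ra/s .\]
For $s\ge2C_1ra$ the last term is at most $1/2$. As $r-r(s)$ is an integer, it is
then at most $2C_1\Delta(W)/s^2$. Now \eqref{Integral} gives
\[\bar h(W)\ll ru+\Delta(W)/u+ra\log(3r)\ll f(W).\]
The constant here does not involve the induction hypothesis. This determines $C$.
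\end{proof}

\begin{proof}[Proof of \eqref{Three}]
The bundle $W=S^m\Omega_X$ is semistable of slope zero and rank
$r=\binom{m+2}2$, and
\[\Delta(W)=rm(m+3)\delta/12\le rm^2\delta.\]
For large $m$ we can apply \eqref{Reduce} with $r_0=2r$ and $u_0=m\sqrt\delta$.
We get $\bar h(W)\ll m^3\sqrt\delta$.

Let $S$ be the kernel of $\pi^*\Omega_X\to\sO(\xi)$. Then $\pi^*W$ has a quotient
$Q$ with graded pieces $S^jS\otimes(m-j)\xi$ for $0\le j\le m/2$. Its first Chern
class is numerically $b\xi$, where
\[b=\sum_{j\le m/2}(j+1)(m-3j/2)\gg m^3.\]
By the definition of $\bar h$, the class $b\xi+D$ is pseudoeffective for some $D$
with $D.H^2\ll m^3\sqrt\delta$. Take $L=D/b$.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of \eqref{Psef}]
Scale $H$ so that $1\le H^n\le2$. Adding an arbitrarily small ample class, we may
assume that $L$ is rational and $\xi+L$ is big. If $\ell=L.H^{n-1}>c_1\sigma$,
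there is nothing to prove. Otherwise $(*)$ holds. Take
$q=\lfloor1/\ell\rfloor$. By \eqref{Lower} and \eqref{Upper},
\[q^{1/2}\ll\sigma^{-2n^2}q^{(2n-1)/(4n-1)} .\]
The two exponents of $q$ differ by $1/(8n-2)$. Hence $q\ll\sigma^{-16n^3}$, that
is, $\ell\gg\sigma^{16n^3}$.
\end{proof}

\begin{proof}[Proof of \eqref{Main} and \eqref{Bounded}]
Suppose 1.) fails, so that $X$ is indecomposable. Then $\delta>0$ by Yau's
theorem. Applying \eqref{Psef} to the divisor from \eqref{Three} gives
$\sqrt\delta\gg\sigma^{432}$. So there is an absolute constant $\epsilon>0$ with
\[c_2(X).H\ \ge\ \epsilon\,\sigma^{864}\,(H^3)^{1/3}.\]
If $\delta<\epsilon$, then $\sigma\le(\delta/\epsilon)^{1/864}<1$, which is 2.).

In the situation of \eqref{Bounded} we have $\sigma=1$, so
$H^3\le(b/\epsilon)^3$. Polarized threefolds with $H^3$ and $K_X.H^2$ bounded form
finitely many deformation families \cite{KM}.
\end{proof}

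\end{document}
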